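\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\sw}{\mathsf w}
\newcommand{\sd}{\mathsf d}
\newcommand{\sq}{\mathsf q}
\newcommand{\se}{\mathsf e}
\newcommand{\bb}{\mathsf b}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
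\DeclareMathOperator{\cost}{cost}

\begin{document}

\title[The Lagrangian threshold for the Vlasov--Poisson system]{The sharp integrability threshold for the Lagrangian structure of the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how integrable a distributional solution of the Vlasov--Poisson system must be in order to be constant along its own characteristics. For $d\ge3$, either sign of the interaction, and in the whole space or in a smooth domain with specular reflection, we prove that every nonnegative solution with bounded velocities that belongs to $L^{3/2}_{t,x,v}$ is renormalized. The exponent is optimal: there are energy conserving solutions in $C_tL^p_{x,v}$ for all $p<3/2$ that are neither renormalized nor Lagrangian. In $\R^3$ it follows that $3/2$ is also the exact threshold for uniqueness with smooth data, and that all finite energy solutions in the Horst--Hunze class are Lagrangian.
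\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth solution of a transport equation is constant along the trajectories of the vector field. Since the work of DiPerna and Lions \cite{DL89}, this principle has been extended to rougher and rougher fields; see \cite{Amb04,CDL08,BC13,ACF15} and the survey \cite{AC14}. The extension depends also on the integrability of the solution. For a divergence-free $W^{1,q}$ field in $\R^n$, solutions in $L^p$ are Lagrangian when $\frac1p+\frac1q\le1$, \cite{DL89}. Modena and Sz\'ekelyhidi \cite{MS18} showed that some restriction of this kind is necessary. For nonnegative solutions, Bru\`e, Colombo, and De Lellis \cite{BCD21}, following Caravenna and Crippa \cite{CC21}, reached the range $\frac{n-1}{np}+\frac1q<1$. Bru\`e, Colombo, and Kumar \cite{BCK24} proved that this range is optimal up to its boundary. See also the recent work \cite{Huy26}.

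Here we study this question for the Vlasov--Poisson system,
\begin{equation}\label{eq.VP}
\de_tf+v\cdot\nabla_xf+\dv_v(Ef)=0,\qquad E=-\nabla V,\qquad -\Delta V=\sigma\rho,\qquad \rho=\int_{\R^d}f\,dv,
\end{equation}
where $\sigma=1$ describes a plasma and $\sigma=-1$ a self-gravitating system. In $\R^3$, classical solutions are global \cite{Pfa92,LP91}. Finite energy distributional solutions exist for data in $L^1\cap L^p$ with $p\ge(12+3\sqrt5)/11\approx1.70$, by Horst and Hunze \cite{HH84}. For rougher data one uses renormalized solutions \cite{DL88}.

Ambrosio, Colombo, and Figalli \cite{ACF17} asked whether the Eulerian description \eqref{eq.VP} really corresponds to a motion of particles (see also \cite{BBC16}). They proved that a solution is Lagrangian provided that it is either \emph{bounded} or \emph{renormalized}. Fern\'andez-Real \cite{FR18} obtained the same result in $C^{2,1}$ domains with specular reflection. These theorems leave out the unbounded distributional solutions, and the linear theory fills only part of the gap. If $f\in L^p$ has bounded velocities, then $E\in W^{1,p}_{\rm loc}$, so \cite{DL89} requires $p\ge2$, and \cite{BCD21}, applied in phase space, requires $p>2-\frac1{2d}$.

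We prove that the correct exponent is $3/2$ in every dimension $d\ge 3$, and that the endpoint is on the Lagrangian side. Heuristically, $\sqrt\rho$ is the local plasma frequency, and the $L^{3/2}$ bound says that almost every particle performs finitely many plasma oscillations. Since renormalization expresses the conservation of the Casimirs $\int\beta(f)$, this is a theorem of Onsager type. Sufficient conditions in terms of fractional derivatives were given in \cite{BBN20}.

The positive result is linear, and holds in the range $\frac2p+\frac1q\le2$. As in \cite{BCD21}, we compare an arbitrary trajectory with a regular one by means of the maximal function estimates of \cite{CDL08}. As in \cite{BBC16}, we use different scales for positions and velocities. The gain comes from inertia: particles whose velocities stay within $\delta$ of each other need a time $2^{-j}$ to create a concentration of width $2^{-j}\delta$. A space-time $L^p$ bound therefore limits such concentrations at \emph{every} time.

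Optimality is proved by convex integration, in the tradition of \cite{DS09,MS18}. In contrast with the linear problem, the field cannot be chosen, and $f$ has to stay nonnegative. Our building blocks are exact solutions of \eqref{eq.VP} that focus into a ball of radius $r$, scatter, and disperse. Up to small powers of $r$, such a cluster has mass $r^{d-2}$ and reaches density $r^{-2}$ for a time $r$. One needs $r^{2-d}$ of them to produce an effect of order one, and they contribute $r^{3-2p}$ to $\iint\rho^p$. Their net effect has the structure of Landau's collision operator. To get bounds that are uniform in time, we let the clusters focus asynchronously, an idea used in a different form in \cite{BCK24}.

Non-uniqueness for \eqref{eq.VP} has been obtained in other regimes: for measure solutions in one dimension \cite{MMZ94}, for a forced one-dimensional equation \cite{Iac26}, and in $\R^3$, by Huang, Wu, and Xiong \cite{HWX26}, for certain bounded data with unbounded velocities. The solutions in \cite{HWX26} are Lagrangian, so that phenomenon is different from the one studied here. For the Vlasov--Navier--Stokes system, see \cite{Li26}.

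The paper is organized as follows. Section~\ref{sec.main} contains the statements, and Section~\ref{sec.rig} the proof of the positive result. In Section~\ref{sec.sub} we introduce subsolutions and state the iterative step. The clusters are built in Section~\ref{sec.cl}, and the construction is completed in Section~\ref{sec.proof}. Three technical lemmas are proved in the Appendix.

\section{Main results}\label{sec.main}

Let $d\ge3$ and $\sigma\in\{\pm1\}$. Let $\Omega$ be either $\R^d$ or a bounded $C^{2,1}$ domain with inward unit normal $n$. In the first case $V$ is the Newtonian potential of $\sigma\rho$, and in the second $V=0$ on $\de\Omega$. We write $b=(v,E)$ and $R_xv=v-2(v\cdot n)n$.

Following \cite{FR18}, we say that $u$ \emph{solves the Vlasov equation with specular reflection}, starting from $u_0$, if there is a function $u^\flat$ on $(0,T)\times\de\Omega\times\R^d$, locally integrable on $\{v\cdot n\neq0\}$, such that $u^\flat(t,x,v)=u^\flat(t,x,R_xv)$ and
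\begin{equation}\label{eq.green}
\int_{\Omega\times\R^d}\varphi_0u_0+\int_0^T\!\!\int_{\Omega\times\R^d}(\de_t\varphi+b\cdot\nabla_{x,v}\varphi)\,u+\int_0^T\!\!\int_{\de\Omega\times\R^d}(v\cdot n)\,\varphi\,u^\flat=0 .
\end{equation}
Here $\varphi\in C^1_c([0,T)\times\overline\Omega\times\R^d)$ is any function vanishing near those boundary points where $t=0$ or $v\cdot n=0$. If $\Omega=\R^d$ there is no boundary term.

\begin{defi}
A weakly continuous function $f\in L^\infty((0,T);L^1_+(\Omega\times\R^d))$ is a \emph{weak solution} of \eqref{eq.VP} if $Ef\in L^1_{\rm loc}([0,T]\times\overline\Omega\times\R^d)$ and $f$ solves the Vlasov equation with specular reflection. It is \emph{renormalized} if $\beta(f)$ solves the same equation, starting from $\beta(f_0)$, for every $\beta\in C^1\cap L^\infty(\R)$.
\end{defi}

A solution is \emph{Lagrangian} if it is transported by the Maximal Regular Flow of $b$ or, in a domain, by its Maximal Specular Flow. Renormalized and Lagrangian solutions coincide. This is \cite[Theorems 2.2 and 4.10]{ACF17} in $\R^d$, and \cite[Theorems 2.7 and 8.6]{FR18} in a domain, where it is stated for $\sigma=1$.

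Our first result gives a sufficient condition for these properties.

\begin{thm}\label{thm.rig}
Let $p,q\in(1,\infty)$ satisfy
\begin{equation}\label{eq.pq}
\frac2p+\frac1q\le2 .
\end{equation}
Then every weak solution with $f\in L^p_{\rm loc}([0,T]\times\Omega\times\R^d)$ and $\rho\in L^q_{\rm loc}([0,T]\times\overline\Omega)$ is renormalized. In particular, this holds if $f\in L^{3/2}((0,T)\times\Omega\times\R^d)$ has bounded support in $v$.
\end{thm}

For unbounded velocities, the theorem covers the whole Horst--Hunze class.

\begin{cor}\label{cor.HH}
Let $\Omega=\R^3$ and $p\ge(15+\sqrt{57})/14\approx1.611$. Every weak solution $f\in L^\infty((0,T);L^p(\R^6))$ with bounded kinetic energy is Lagrangian, and $\int\psi(f_t)\,dx\,dv$ is constant for every Borel function $\psi\ge0$.
\end{cor}

Our second result shows that the exponent $3/2$ cannot be lowered, in any dimension and in any domain.

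\begin{thm}\label{thm.flex}
Let $\bar f$ be a weak solution with bounded support in $v$. Suppose that $\bar f$ and its potential are $C^\infty$ for $(t,x)$ near a point of $(0,T)\times\Omega$ at which $\nabla_x\bar\rho\ne0$. Then there are infinitely many weak solutions $f$ such that:
\begin{enumerate}[(i)]
\item $f=\bar f$ outside a compact subset of $(0,T)\times\Omega\times\R^d$;
\item $f-\bar f\in C([0,T];L^p(\Omega\times\R^d))$ for every $1\le p<3/2$;
\item $\iint|v|^2(f_t-\bar f_t)\,dx\,dv+\sigma\int(|E_t|^2-|\bar E_t|^2)\,dx=0$ for every $t$;
\item $f$ is not renormalized.
\end{enumerate}
\end{thm}

Together, the two theorems also identify the uniqueness class for smooth data.

\begin{cor}\label{cor.uniq}
Let $\Omega=\R^3$, $T>0$, and $0\le f_0\in C^\infty_c(\R^6)$, $f_0\not\equiv0$. Consider weak solutions starting from $f_0$ with bounded support in $v$. Exactly one of them belongs to $L^{3/2}((0,T)\times\R^6)$. Infinitely many of them conserve the energy and belong to $C([0,T];L^p(\R^6))$ for all $1\le p<3/2$.
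\end{cor}

\begin{rem}
We prove that \eqref{eq.pq} is optimal only at the point $p=q=3/2$, which is the relevant one for bounded velocities. We do not claim that the exponent in Corollary~\ref{cor.HH} is optimal.
\end{rem}

\subsection{Notation}
We write $\cT=\de_t+v\cdot\nabla_x$, $\jb{y}=(1+|y|^2)^{1/2}$, and $\jb{s,x}=\jb{(s,x)}$. The operator $\Delta^{-1}$ is convolution with the fundamental solution in $\R^d$, and $\Pi_u$ is the orthogonal projection onto $u^\perp$. If $J$ is a ball, $2J$ is the concentric ball of twice the radius.

\section{Uniqueness of the trajectories and Theorem~\ref{thm.rig}}\label{sec.rig}

Theorem~\ref{thm.rig} follows from a local statement that does not use the Poisson equation.

\begin{thm}\label{thm.lin}
Let $\Omega\subset\R^d$ be open, let $p,q\in(1,\infty)$ satisfy \eqref{eq.pq}, and let $E\in L^q((0,T);W^{1,q}_{\rm loc}(\Omega))$. Let $f\ge0$ be such that $f\in L^p_{\rm loc}$ and $Ef\in L^1_{\rm loc}$ on $[0,T]\times\Omega\times\R^d$, and let $f_0\in L^1_{\rm loc}(\Omega\times\R^d)$. If $(f,f_0)$ satisfies \eqref{eq.green} for all $\varphi\in C^1_c([0,T)\times\Omega\times\R^d)$, then so does $(\beta(f),\beta(f_0))$, for every $\beta\in C^1\cap L^\infty(\R)$.
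\end{thm}

Lowering $p$, we assume from now on that equality holds in \eqref{eq.pq}. Then $1<p<2$.

\subsection{A local superposition principle}
Fix an open ball $U\Subset\Omega\times\R^d$, and let $U^*=U\cup\{\infty\}$ be its one-point compactification. We localize by compactifying, as in \cite[Section 5]{ACF17}.

\begin{lem}\label{lem.sup}
There are finite measures $\eta,\bar\eta$ on $C([0,T];U^*)$, concentrated on curves that solve $\dot\gamma=b(t,\gamma)$ while they are in $U$, and a set of times $\mathcal S\ni0$ of full measure, with the following property. For $t\in\mathcal S$, the restrictions to $U$ of the laws of $\gamma(t)$ under $\eta$ and $\bar\eta$ have densities $f_t$ and $1$, respectively.
\end{lem}

\begin{proof}
Both $u=f$ and $u=1$ solve the continuity equation with field $b$. Testing with a cut-off shows that $\int_Uu_t\le C$ for a.e.\ $t$. Take a smooth $\chi\ge0$ with $U=\{\chi>0\}$, and put $\Phi(z)=(\chi(z),\chi(z)z)$ and $\Phi(\infty)=0$. This is a homeomorphism of $U^*$ onto a compact subset of $\R^{2d+1}$, and its inverse is smooth away from $0$. The measures
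\[
\Phi_\#(u_t1_U\,dz)+\Big(C-\int_Uu_t\Big)\delta_0
\]
have constant mass. They solve the continuity equation with the integrable field $(D\Phi\,b)\circ\Phi^{-1}$, extended by zero. By the superposition principle \cite[Theorem 3.4]{AC14}, they are the time marginals of a measure concentrated on integral curves of this field. We pull this measure back by $\Phi$.
\end{proof}

For $s\in\mathcal S$, let $\eta_z$ and $\bar\eta_z$ be the disintegrations of $\eta$ and $\bar\eta$ with respect to $z=\gamma(s)$, and define
\[
\pi=\int_U\eta_z\otimes\bar\eta_z\;f_s(z)\,dz .
\]
The marginals of $\pi$ are $\eta$ and $f_s(\gamma(s))\bar\eta$, both restricted to $\{\gamma(s)\in U\}$.

\begin{prop}\label{prop.traj}
For $\pi$-a.e.\ $(\gamma,\bar\gamma)$, the two curves coincide on every interval containing $s$ on which both stay in $U$.
\end{prop}

\begin{proof}
By reversing time and velocities, it is enough to look forward in time. We translate so that $s=0$, and fix a rational time $t_1>0$. We write $\gamma=(X,\dot X)$ and $\bar\gamma=(\bar X,\dot{\bar X})$. After multiplying $E$ by a cut-off, we can assume that $E\in L^q((0,T);W^{1,q}(\R^d))$. We divide the proof into three steps.

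\smallskip\noindent{\bf Step 1: Good pairs.}
Put $H=|\nabla E|$, $F=f1_U$, and $\varrho=\int F\,dv$, so that $\varrho\in L^p_{t,x}$. Let $(H)_\delta(x)$ be the average of $H$ on $B_\delta(x)$, and let $M$ be the maximal operator in $x$. Let $\mathcal MF(t,x,v)$ be the supremum of the averages of $F_t$ over all products $B_{\delta'}(x)\times B_\delta(v)$. It is bounded by an iterated maximal function, so $\mathcal MF\in L^p$.

For $\Lambda\ge1$, let $\cG$ be the set of pairs of integral curves with $\gamma(0)=\bar\gamma(0)$ that stay in $U$ during $[0,t_1]$, such that $X(t)$ and $\bar X(t)$ are Lebesgue points of $E_t$ for a.e.\ $t$, and
\begin{equation}\label{eq.good}
f_0(\gamma(0))+\int_0^{t_1}MH(t,\bar X(t))\,dt+\int_0^{t_1}(\mathcal MF)^{p-1}(t,\gamma(t))\,dt\le\Lambda .
\end{equation}
Since $MH\in L^q$ and $F(\mathcal MF)^{p-1}\in L^1$, almost every pair that stays in $U$ belongs to $\cG$ for some $\Lambda$. We fix $\Lambda$. Constants may depend on $\Lambda$, but not on the parameters $\delta$ and $j$ below.

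Let $\delta\in(0,1)$ and $\delta_j=2^{-j}\delta$. If $x,\bar x$ are Lebesgue points with $|x-\bar x|\le T\delta$, the Poincar\'e inequality on dyadic balls gives
\begin{equation}\label{eq.poinc}
|E(x)-E(\bar x)|\lesssim\delta\,MH(\bar x)+\delta\sum_{j\ge0}2^{-j}(H)_{\delta_j}(x),\qquad (H)_{\delta_j}(x)\lesssim2^{jd}MH(\bar x).
\end{equation}
We also use the classical inequality, valid for any two Lebesgue points,
\begin{equation}\label{eq.lusin}
|E(x)-E(y)|\lesssim|x-y|\,\big(MH(x)+MH(y)\big).
\end{equation}
Finally, set
\[
D(t)=\int_0^t|E(t',X)-E(t',\bar X)|\,dt',\qquad \cG_\delta(t)=\cG\cap\{D(t)\le\delta\}.
\]
Pairs in $\cG_\delta(t)$ satisfy $|\dot X-\dot{\bar X}|\le\delta$ and $|X-\bar X|\le T\delta$ on $[0,t]$.

\smallskip\noindent{\bf Step 2: Concentrations persist.}
We claim that, for every $t\le t_1$ and every cell $\mathcal C=B_{\delta_j}(x)\times B_\delta(v)$,
\begin{equation}\label{eq.cell}
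\pi(\mathcal A)\lesssim2^{j/(p-1)}|\mathcal C|,\qquad\text{where }\ \mathcal A=\cG_\delta(t)\cap\{\gamma(t)\in\mathcal C\}.
\end{equation}
Fix one pair $(\gamma^*,\bar\gamma^*)\in\mathcal A$. Any other pair in $\mathcal A$ has $|\bar\gamma(t)-\bar\gamma^*(t)|\lesssim\delta$. By \eqref{eq.good}, \eqref{eq.lusin}, and Gr\"onwall's lemma, $|\bar\gamma-\bar\gamma^*|\lesssim\delta$ on $[0,t]$. Hence $|\dot X-\dot X^*|\lesssim\delta$ on $[0,t]$. Since $|X(t)-X^*(t)|\le2\delta_j$, it follows that
\[
\gamma(t')\in\gamma^*(t')+B_{C\delta_j}\times B_{C\delta}\qquad\text{for }\ \max\{0,t-2^{-j}\}\le t'\le t .
\]
If $t\le2^{-j}$, we take $t'=0$ and use $f_0(\gamma(0))\le\Lambda$ to get $\pi(\mathcal A)\lesssim|\mathcal C|$. Otherwise, $\pi(\mathcal A)\lesssim|\mathcal C|\,\mathcal MF(t',\gamma^*(t'))$ for a.e.\ $t'\in[t-2^{-j},t]$. We raise this to the power $p-1$, integrate in $t'$, and use \eqref{eq.good} for $\gamma^*$. This proves \eqref{eq.cell}.

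Let $\nu$ be the law of $X(t)$ under the restriction of $\pi$ to $\cG_\delta(t)$. The velocities in $U$ can be covered by $C\delta^{-d}$ balls of radius $\delta$, so \eqref{eq.cell} gives $\nu(B_{\delta_j}(x))\lesssim2^{j/(p-1)}|B_{\delta_j}|$. Also, $\nu\le\varrho_t\,dx$ for a.e.\ $t$. By Fubini's theorem,
\begin{equation}\label{eq.aj}
\int_0^{t_1}\!\!\int_{\cG_\delta(t)}(H)_{\delta_j}(t,X(t))\,d\pi\,dt\lesssim a_j:=\iint H\,\min\{2^{j/(p-1)},M\varrho\}\,dx\,dt .
\end{equation}
The numbers $a_j$ do not depend on $\delta$. Since $1<p<2$, we have $\sum_j2^{-j}\min\{2^{j/(p-1)},m\}\lesssim m^{2-p}$ for all $m\ge0$. As $\frac1q+\frac{2-p}p=1$, H\"older's inequality yields
\begin{equation}\label{eq.summable}
\sum_{j\ge0}2^{-j}a_j\lesssim\iint H\,(M\varrho)^{2-p}\,dx\,dt<\infty .
\end{equation}

\smallskip\noindent{\bf Step 3: Conclusion.}
Consider a pair in $\cG$ with $D(t_1)>0$, and let $\delta<D(t_1)$. The integral of $D'$ over $\{0<D\le\delta\}$ equals $\delta$. Thus \eqref{eq.poinc} gives, for every $N$,
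\[
1\le C_N\int_{\{0<D\le\delta\}}MH(t,\bar X)\,dt+C\sum_{j>N}2^{-j}\int_{\{D\le\delta\}}(H)_{\delta_j}(t,X)\,dt .
\]
As $\delta\downarrow0$, the sets $\{0<D\le\delta\}$ decrease to the empty set, so the first term tends to zero. By Fatou's lemma and \eqref{eq.aj},
\[
\pi\big(\cG\cap\{D(t_1)>0\}\big)\lesssim\sum_{j>N}2^{-j}a_j .
\]
The right-hand side tends to zero as $N\to\infty$, by \eqref{eq.summable}.
\end{proof}

\subsection{Renormalization}

\begin{proof}[Proof of Theorem~\ref{thm.lin}]
Let $s<t$ belong to $\mathcal S$, and let $\mathcal A_{s,t}$ be the set of curves that stay in $U$ during $[s,t]$. By Proposition~\ref{prop.traj} and continuity, if one curve of a typical pair reaches $\infty$, the other does so at the same time. Therefore, the restrictions to $\mathcal A_{s,t}$ of $\eta$ and of $f_s(\gamma(s))\bar\eta$ induce the same measure on $C([s,t];U)$. Starting from $t$ instead of $s$, the same is true of $f_t(\gamma(t))\bar\eta$. Hence
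\[
f_s(\gamma(s))=f_t(\gamma(t))\qquad\text{for $\bar\eta$-a.e. }\gamma\in\mathcal A_{s,t}.
\]
By Fubini's theorem, for $\bar\eta$-a.e.\ $\gamma$ the function $f_t(\gamma(t))$ is essentially constant on each component of $\{t:\gamma(t)\in U\}$. On a component containing $0$, its value is $f_0(\gamma(0))$. Thus, for $\varphi\in C^1_c([0,T)\times U)$,
\[
\iint\beta(f)(\de_t\varphi+b\cdot\nabla\varphi)=\int\!\!\int_0^T\beta(f_t(\gamma(t)))\,\frac d{dt}\varphi(t,\gamma(t))\,dt\,d\bar\eta=-\int\beta(f_0)\varphi_0 .
\]
A partition of unity completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.rig}]
By elliptic regularity, $E\in L^q((0,T);W^{1,q}_{\rm loc}(\overline\Omega))$. Theorem~\ref{thm.lin} then gives the result for test functions supported away from $\de\Omega$.

At the boundary we use Mischler's trace theorem \cite{Mis00}. It states that, if $E\in L^1((0,T);W^{1,1}(\Omega))$ and $u$ is a bounded distributional solution of the Vlasov equation in $(0,T)\times\Omega\times\R^d$, then there is a bounded function $u^\flat$ such that $\beta(u)$ satisfies the Green formula with boundary value $\beta(u^\flat)$, for every $\beta\in C^1$.

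Apply it to $u=\arctan f$, and put $f^\sharp=\tan u^\flat\in[0,\infty]$. If $\beta\in C^1$ is constant near infinity, then $\beta(f)$ satisfies \eqref{eq.green} with boundary value $\beta(f^\sharp)$. Let such functions $\beta$ increase to the identity, and take $\varphi\ge0$ whose support meets the boundary only where $v\cdot n$ has a fixed sign. By monotone convergence, $f^\sharp=f^\flat$ almost everywhere. Thus $f^\sharp$ is finite and specular. A general $\beta\in C^1\cap L^\infty$ is reached by bounded pointwise approximation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.HH}]
We can assume $p<\infty$. The usual interpolation with the kinetic energy gives $\rho\in L^\infty_tL^q_x$ for $q=\frac{5p-3}{3p-1}$. Condition \eqref{eq.pq} becomes $7p^2-15p+6\ge0$, which holds in the stated range. Since $q>6/5$, we also have $E\in L^\infty_tL^2_x$. The conclusion now follows from \cite[Theorems 2.2 and 2.3]{ACF17}: a renormalized solution in $\R^3$ with time-integrable kinetic and potential energies is transported by a global flow and conserves all Casimirs.
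\end{proof}

\section{Subsolutions and collisional fluxes}\label{sec.sub}

We turn to Theorem~\ref{thm.flex}. The construction is local. Fix a bounded open interval $I$, an open ball $B$ of positions, and open balls $\cV\Subset\cW$ of velocities.

\begin{defi}\label{defi.sub}
A \emph{subsolution} is a pair $(f,V)$, smooth on $\bar I\times\bar B\times\R^d$, with $f\ge0$ and $-\Delta V=\sigma\rho$, such that:
\begin{enumerate}[(i)]
\item $Q:=\cT f+\dv_v(Ef)$ belongs to $C_c^\infty(I\times B\times\cW)$, and $\int Q\,(1,v,|v|^2)\,dv=0$;
\item $f>0$ on $\bar I\times\bar B\times\bar\cV$, and $f=0$ for $v$ outside a compact subset of $\cW$;
\item there are $x^*\in\de B$ and a direction $\nu$ such that $\de_\nu\rho(t,x^*)\ne0$ for all $t\in\bar I$.
\end{enumerate}
\end{defi}

Thus, a subsolution solves the Vlasov--Poisson system with a conservative collision term. We will show that any such term can be reproduced by the collisionless dynamics.

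\begin{thm}\label{thm.h}
Let $(f,V)$ be a subsolution, $1\le p_0<3/2$, and $\lambda>0$. There are $g\in\bigcap_{1\le p<3/2}C(\R;L^p(\R^{2d}))$ and $V_g\in C(\R;H^1(\R^d))$, supported in $\bar I\times\bar B\times\bar\cW$ and $\bar I\times\bar B$ respectively, such that $-\Delta V_g=\sigma\int g\,dv$ in $\R^d$ and, with $E_g=-\nabla V_g$:
\begin{enumerate}[(i)]
\item $f+g\ge0$ and $\sup_t\|g_t\|_{L^{p_0}}\le\lambda$;
\item $(E+E_g)(f+g)-Ef\in L^1$, and $\cT g+\dv_v\big((E+E_g)(f+g)-Ef\big)=-Q$ in $\mathcal D'(\R^{1+2d})$;
\item $\iint|v|^2g\,dx\,dv+\sigma\int(|E+E_g|^2-|E|^2)\,dx=0$ for every $t$.
\end{enumerate}
\end{thm}

We need compactly supported inverse divergences. The first one below is Bogovski\u\i's operator \cite{Bog79}. For operators of the second kind, see \cite{IO16}.

\begin{lem}\label{lem.bog}
For every ball $B$ there is a linear map $\cB:C_c^\infty(B)\to C_c^\infty(B;\R^d)$ such that $\dv\cB u=u$ whenever $\int u=0$. The support of $\cB u$ lies in the convex hull of $\supp u\cup\frac12B$. The map is bounded on $L^1$, $W^{1,1}$, and each $C^k$, and $|\cB u|\lesssim|x|^{1-d}*|u|$.

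Moreover, if $u\in C_c^\infty(B;\R^d)$ satisfies $\int u=0$ and $\int x\wedge u=0$, then $u=\dv S$ for a symmetric matrix field $S$ that depends linearly on $u$, has the same support property, and satisfies $\|S\|_{C^k}\lesssim\|u\|_{C^{k+1}}$.
\end{lem}

We write $\cB_v$ for the corresponding operator on $\cW$. In particular, $Q=\dv_v\cB_vQ$, and $\cB_vQ$ is a flux in the following sense.

\begin{defi}
A \emph{flux} is a field $R\in C_c^\infty(I\times B\times\cW;\R^d)$ with $\int R\,dv=0$ and $\int v\cdot R\,dv=0$. An \emph{atom} is a flux supported in $I\times B\times J$, for a given open ball $J$ with $2J\Subset\cW$. Its cost is
\[
\cost(R)=|J|\iint\sup_v|R|\,dx\,dt .
\]
For a flux $R$, we let $[R]$ be the infimum of $\sum_k\cost(R_k)$ over all finite decompositions $R=\sum_kR_k$ into atoms.
\end{defi}

Clearly $\|R\|_{L^1}\le[R]$. The converse holds up to a logarithm.

\begin{lem}\label{lem.atoms}
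Let $K\Subset\cW$. For all sufficiently small $\ell>0$, depending on $K$, and every flux $R$ with velocity support in $K$,
\[
[R]\lesssim|\log\ell|\,\|R\|_{L^1}+\ell\,\|\nabla_vR\|_{L^\infty}.
\]
\end{lem}

Both lemmas are proved in the Appendix. The iteration removes one atom at a time.

\begin{prop}\label{prop.step}
Let $(f,V)$ be a subsolution, $R$ an atom, $p\in(\frac43,\frac32)$, and $\lambda>0$. There are $g\in C_c^\infty(I\times B\times\cW)$, $V_g\in C_c^\infty(I\times B)$, and a flux $R'$ such that $(f+g,V+V_g)$ is a subsolution and
\begin{gather}
\cT g+\dv_v\big((E+E_g)(f+g)-Ef\big)=\dv_v(R'-R),\label{eq.step1}\\
[R']+\sup_t\big(\|g_t\|_{L^p}+\|E_g(t)\|_{L^2}\big)\le\lambda,\label{eq.step2}\\
\|(E+E_g)(f+g)-Ef\|_{L^1}\le C(d,p)\cost(R)+\lambda.\label{eq.step3}
\end{gather}
\end{prop}

\section{A lattice of clusters}\label{sec.cl}

We fix the data of Proposition~\ref{prop.step}, with $R\ne0$ and $J=B_\ell(v_0)$. Choose $a=a(d,p)$ such that
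\[
0<a<\min\Big\{\frac1{8(d+4)},\frac{3-2p}{3d+1}\Big\}.
\]
All scales are powers of a single parameter $r\downarrow0$:
\begin{equation}\label{eq.par}
\eps=r^a,\qquad\delta=\eps^2,\qquad\tau=\eps^{2d+4},\qquad\mu=\eps r^{d-2},\qquad h^{d+1}=\eps\mu .
\end{equation}
A cluster will have radius $r$, mass of order $\mu$, and lifetime $\tau$, and it will deflect its particles by about $\eps$. The clusters will be at distance $h$ from each other in space-time, and we will mollify them in $v$ at scale $\delta$. Notice that $r\ll h\le r^{1/4}\le\eps^2\delta\tau$.

We also set $L=|\log r|$ and $\kappa=\tau L/\eps$. From now on, implicit constants may depend on everything except $r$, and $c$ denotes a positive constant that may change from line to line. A smooth function depending on $r$ is \emph{negligible} if each of its $C^k$ norms is $O(r^c)$.

\subsection{The profile of a cluster}
Given $G=G(s,y,v)$, let $\hat E[G](s,\cdot)$ be the whole-space field generated by $G(s,x-sv,v)$. Thus,
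\[
\hat E[G](s,y+sv)=\iint K\big(y-y_*+s(v-v_*)\big)\,G(s,y_*,v_*)\,dy_*\,dv_*,
\]
where $K(x)=\sigma c_dx/|x|^d$ and $\dv K=\sigma\delta_0$. Our profiles depend also on a parameter $z\in I\times B$.

Put $\phi(y)=\jb y^{-d-a}$, and fix a radial $0\le\psi\in C_c^\infty(\R^d)$, $\psi\not\equiv0$. Let $\Theta$ be a smooth probability density with $\{\Theta>0\}=B_{3/2}$, and let $\Theta_J(v)=\ell^{-d}\Theta((v-v_0)/\ell)$.

\begin{lem}\label{lem.prof}
There are $0\le A\in C_c^\infty(I\times B)$ and a smooth field $\bb(z,v)$ such that the time-independent profile
\[
F_0(z;y,v)=A(z)\,\Theta_J(v)\big(\phi(y)+\bb(z,v)\cdot\nabla\psi(y)\big)
\]
is nonnegative and satisfies, with $C=C(d,p)$,
\begin{gather}
\iint\hat E[F_0](s,y+sv)\,F_0\,dy\,ds=-R(z,v),\label{eq.born}\\
\iiint\big|\hat E[F_0](s,y+sv)\big|\,F_0\,dy\,dv\,ds\le\frac C\ell A(z)^2,\qquad\int A^2\,dz\le C\ell\cost(R).\label{eq.borncost}
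\end{gather}
\end{lem}

\begin{proof}
{\bf Step 1: The flux of a profile.}
For $u\ne0$, let $K_u(x)=\int_\R K(x+su/|u|)\,ds$. This field is odd, orthogonal to $u$, invariant under translations along $u$, and of size $C|\Pi_ux|^{2-d}$. The function $\Phi=\phi*\psi$ is radial and positive. By symmetry, $\int K_u\otimes\nabla\Phi\,dx=c_*\Pi_u$. Taking the trace and integrating by parts,
\[
(d-1)c_*=-\sigma\int_\R\Phi(se_1)\,ds\ne0 .
\]
Now expand the left-hand side of \eqref{eq.born}, and put $x=y-y_*$. The terms of degree $0$ and $2$ in $\bb$ pair $K_{v-v_*}$ with even functions of $x$, so they vanish. The remaining terms give the Landau-type expression
\begin{equation}\label{eq.landau}
c_*A^2\,\Theta_J(v)\int\frac{\Pi_{v-v_*}}{|v-v_*|}\big(\bb(v)-\bb(v_*)\big)\,\Theta_J(v_*)\,dv_* .
\end{equation}
If $|\bb||\nabla\psi|\le\phi$, then $0\le F_0\le2A\Theta_J\phi$. The same computation with $|K|$ in place of $K$ then proves absolute convergence and the first bound in \eqref{eq.borncost}.

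\smallskip\noindent{\bf Step 2: Inversion.}
On $C(\bar B_2;\R^d)$ consider the operator
\[
\mathcal L\bb(v)=\int\frac{\Pi_{v-v_*}}{|v-v_*|}\big(\bb(v)-\bb(v_*)\big)\Theta(v_*)\,dv_*=\Sigma(v)\bb(v)-\mathcal K\bb(v).
\]
The matrix $\Sigma$ is smooth and positive definite. The gradient of $\Pi_v/|v|$ is locally integrable because $d\ge3$, so $\mathcal K$ gains one derivative. Hence $\mathcal L$ is Fredholm of index zero, and $\bb$ is smooth whenever $\mathcal L\bb$ is. Moreover,
\begin{equation}\label{eq.symm}
\int\Theta\,\tilde\bb\cdot\mathcal L\bb=\frac12\iint\Theta(v)\Theta(v_*)\,\big(\tilde\bb(v)-\tilde\bb(v_*)\big)\cdot\frac{\Pi_{v-v_*}}{|v-v_*|}\big(\bb(v)-\bb(v_*)\big).
\end{equation}
If $\mathcal L\bb=0$, then $\bb(v)-\bb(v_*)$ is a multiple of $v-v_*$ for all $v,v_*\in B_{3/2}$. The three factors associated with a nondegenerate triangle must agree, so $\bb=b_0+b_1v$ on $B_{3/2}$, with $b_0\in\R^d$ and $b_1\in\R$. The equation $\Sigma\bb=\mathcal K\bb$ extends this identity to $\bar B_2$. The kernel therefore has dimension $d+1$. By \eqref{eq.symm}, the range consists exactly of those $u$ with $\int\Theta u=0$ and $\int\Theta\,v\cdot u=0$.

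Fix a bounded linear right inverse of $\mathcal L$. After rescaling $J$ to $B_1$, the function $R(z,\cdot)/\Theta$ is smooth and lies in the range. Thus we can make \eqref{eq.landau} equal to $-R$ with
\[
\sup_v|\bb|\le CA^{-2}\ell^{d+1}\sup_v|R| .
\]
Choose $A$ positive on the projection of $\supp R$, with $A^2\ge C_1\ell^{d+1}\sup_v|R|$ and $\int A^2\le2C_1\ell^{d+1}\int\sup_v|R|$. Then $\bb$ is smooth in $(z,v)$. If $C_1=C_1(d,p)$ is large, we have $|\bb||\nabla\psi|\le\phi$.
\end{proof}

\subsection{A single cluster}
Fix cut-offs $0\le\chi_0\in C_c^\infty(B_1)$, equal to $1$ on $B_{1/2}$, and $0\le\Lambda\in C_c^\infty(\cW)$, equal to $1$ near $\bar\cV$. Let $G(z;s,y,v)$ solve
\begin{equation}\label{eq.G}
\de_sG+\eps\hat E[G](s,y+sv)\cdot(\nabla_v-s\nabla_y)G=0,\qquad G|_{s=0}=\chi_0\Big(\frac{ry}\tau\Big)\big(F_0+\eps A\,\Lambda(v)\phi(y)\big).
\end{equation}
For $z=(t_z,x_z)$ and $|t-t_z|\le\tau$, define
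\[
g_z(t,x,v)=\frac\mu{r^d}\,G\Big(z;\frac{t-t_z}r,\frac{x-x_z-(t-t_z)v}r,v\Big).
\]
Since $\mu r^{2-d}=\eps$, this is an exact solution of \eqref{eq.VP} in the whole space. The slowly decaying term $\eps A\Lambda\phi$ provides a halo that will absorb the signed corrections made later.

We denote the potential and the field of $g_z$ by $V_z$ and $E_z$, and we set
\[
(\rho_z,j_z,P_z,\sq_z)=\int(1,v,v\otimes v,|v|^2v)\,g_z\,dv,\qquad Z_z=\Delta^{-1}j_z,\qquad\sd_z=r+|(t,x)-z|.
\]
Let $M(E)=\sigma(\frac12|E|^2{\rm Id}-E\otimes E)$, so that $\rho E=-\dv M(E)$, and let $M(\cdot,\cdot)$ be the associated symmetric bilinear form. The moments of a cluster, like those of any subsolution, satisfy
\begin{equation}\label{eq.mom}
\de_t\rho+\dv j=0,\qquad\de_tj+\dv(P+M(E))=0,\qquad\de_t\tr P+\dv\sq=2E\cdot j .
\end{equation}
Finally, fix $\zeta\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and define
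\[
\|G\|_{n,a}=\max_{|\alpha|+|\beta|+|\gamma|\le n}\ \sup_{z,y,v}\ \jb y^{d+a+|\alpha|}\,|\de_y^\alpha\de_v^\beta\de_z^\gamma G| .
\]

The next lemma is a version of the small data theory of Bardos and Degond \cite{BD85}. Its proof is in the Appendix.

\begin{lem}\label{lem.cl}
For small $r$, the solution $G\ge0$ exists and is smooth for $|s|\le\tau/r$. Along characteristics, $v$ changes by $O(\eps)$ and $y$ by $O(\eps L)$. Moreover:
\begin{enumerate}[(i)]
\item $\|\de_s^kG\|_{n,a}\lesssim\jb s^{-k}$ for all $k,n$. The potential $\hat V$ of $\hat E[G]$ satisfies $|\de_s^k\de_x^\alpha\de_z^\gamma\hat V|\lesssim\jb s^{-k}\jb{s,x}^{2-d-|\alpha|}$.
\item Each moment $m_z$ of $g_z$ satisfies $|m_z|+\sd_z|\nabla_{t,x}m_z|\lesssim A(z)\mu\,\sd_z^{-d}$. Also,
\[
|\de_t^k\de_x^\alpha V_z|\lesssim A(z)\mu\,\sd_z^{2-d-k-|\alpha|}\qquad\text{for }k\le2,
\]
and $Z_z$ satisfies the same bound for $k\le1$.
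\item If $|(t,x)-z|\le h$ and ${\rm dist}(v,\cV)\le\delta$, then $g_z\gtrsim\eps^2A(z)\mu\,\sd_z^{-d}$.
\item $R+\iint\zeta(rs/\tau)\,\hat E[G]\,G\,dy\,ds$ is a negligible function of $(z,v)$, and
\[
\int_{|t-t_z|\le\tau}\int|E_z|\,\rho_z\,dx\,dt\le h^{d+1}\Big(\frac{C(d,p)}\ell A(z)^2+O(r^c)\Big).
\]
\end{enumerate}
\end{lem}

\subsection{The lattice}
Fix a badly approximable vector $\theta\in\R^d$, that is, $|n-m\theta|\gtrsim|m|^{-1/d}$ for all $n\in\Z^d$ and $m\in\Z\setminus\{0\}$; see \cite[Chapter II]{Sch80}. The clusters are centered at the points of
\[
\Gamma=\{h(k+\theta\cdot n,\,n):k\in\Z,\ n\in\Z^d\}.
\]
The shear by $\theta$ makes their focusing times equidistributed down to the scale $r$.

\begin{lem}\label{lem.quad}
Let $(\ell_t,\ell_x)$ be either $(\delta\tau,\delta\tau)$ or $(r,1)$. Let $\Psi$ be supported in a fixed compact subset of $\R^{1+d}$, with $|\de_t^k\de_x^\alpha\Psi|\lesssim r^{-C_0}\ell_t^{-k}\ell_x^{-|\alpha|}$ for all $k,\alpha$. Then
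\[
h^{d+1}\sum_{z\in\Gamma}\Psi(z)=\int\Psi\,dz+O(r^N)\qquad\text{for every }N .
\]
\end{lem}

\begin{proof}
We use Poisson summation. For every $N$ we have $|\hat\Psi(\omega,\xi)|\lesssim r^{-C_0}(\ell_t|\omega|+\ell_x|\xi|)^{-N}$. It therefore suffices to show that $\ell_t|\omega|+\ell_x|\xi|\gtrsim r^{-c}$ at the nonzero points $(\omega,\xi)=h^{-1}(m,n-m\theta)$ of the dual lattice. In the first case this follows from $h\le\eps^2\delta\tau$. In the second case it is clear if $m=0$, while for $m\neq0$
\[
r|\omega|+|\xi|\gtrsim h^{-1}\big(r|m|+|m|^{-1/d}\big)\gtrsim h^{-1}r^{1/(d+1)}\ge\eps^{-2/(d+1)} .\qedhere
\]
\end{proof}

All sums below run over $z\in\Gamma\cap\supp A$, and have $O(h^{-d-1})$ terms. Let $D_z\subset\R^{1+d}$ be the ball with center $z$ and radius $c_0h$, where $c_0<1$ is such that these balls are disjoint. Given $(t,x)$, let $\sum'$ denote the sum over those $z$ with $|t-t_z|\le\tau$ and $(t,x)\notin D_z$. Comparison with an integral gives
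\begin{equation}\label{eq.far}
{\sum}'\mu\,\sd_z^{-k}\lesssim\kappa\quad\text{for }0\le k\le d,\qquad{\sum}'\mu\,\sd_z^{-d-1}\lesssim L/\eps .
\end{equation}
The nearest cluster is accounted for by the weight
\[
\sw=\sum_zA(z)\mu\,\sd_z^{-d}\,1_{D_z}.
\]
By Lemma~\ref{lem.quad}, a time interval of length $r$ contains $O(rh^{-d-1})$ of the times $t_z$. Since $d(p-1)>1$, we obtain
\begin{equation}\label{eq.wp}
\sup_t\|\sw\|_{L^p_x}^p\lesssim\sup_t\ \mu^p\sum_z(r+|t-t_z|)^{d-dp}\lesssim\mu^ph^{-d-1}r^{d+1-dp}=\eps^{p-2}r^{3-2p}.
\end{equation}
This is the only place where $p<3/2$ is needed. It shows in particular that $\sup_t\|\sw\|_{L^1_x}\lesssim r^c$. We also record that
\begin{equation}\label{eq.near}
\sum_z\int_{D_z}\mu\,\sd_z^{-d-1}\lesssim L/\eps,\qquad\sum_z\int_{D_z}\mu^2\sd_z^{1-2d}\lesssim1 .
\end{equation}

\begin{defi}
A smooth function $u$ on $I\times B$, depending on $r$, is \emph{moderate} if $|u|\lesssim r^c+\sw$ and $\|\nabla_{t,x}u\|_{L^1}\lesssim r^c$. It is \emph{admissible} if, in addition, $|u|\lesssim r^c+\delta^2\sw$.
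\end{defi}

Negligible functions are admissible. Both classes are stable under sums, and under products with functions bounded in $C^1$. Furthermore,
\begin{equation}\label{eq.Badm}
u\text{ moderate and compactly supported}\quad\Longrightarrow\quad\cB u\text{ admissible}.
\end{equation}
Indeed, $|x|^{1-d}*(\sd_z^{-d}1_{D_z})\lesssim L\,\sd_z^{1-d}1_{\{|t-t_z|\le h\}}$. By \eqref{eq.far}, this gives $|x|^{1-d}*\sw\lesssim\kappa L+hL\sw$, and $hL\le\delta^2$. The gradient bound follows from Lemma~\ref{lem.bog}.

\subsection{The sum of the clusters}
Let $\zeta_z(t)=\zeta((t-t_z)/\tau)$. The superscript $1$ denotes summation against these cut-offs:
\[
g^1=\sum_z\zeta_zg_z,\qquad V^1=\sum_z\zeta_zV_z,\qquad M^1=\sum_z\zeta_zM(E_z),
\]
and likewise for $E^1,Z^1,\rho^1,j^1,P^1,\sq^1$. Let $\eta_\delta=\delta^{-d}\eta(\cdot/\delta)$ be a standard radial mollifier in $v$, supported in $B_\delta$. Fix concentric balls $\frac12B\Subset B'\Subset B''\Subset B$ with $\supp A\subset I\times B'$. Since $\zeta_zg_z$ is supported where $|(t,x)-z|\lesssim\tau$, the function $g^1$ is supported in a fixed compact subset of $I\times B'\times\cW$.

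\begin{lem}\label{lem.sum}
The following hold on $I\times B$.
\begin{enumerate}[(i)]
\item $\sum_z\zeta_z'\,\eta_\delta*g_z+\dv_vR$ is negligible. So is $\sum_z\zeta_z'u_z$, if $u_z$ is any of $\rho_z$, $j_z$, $\tr P_z$, $V_z$, $\de_tV_z$, $Z_z$.
\item $V^1$ and $M^1$ are negligible on $I\times(B\setminus B')$.
\item $V^1$, $\nabla_{t,x}V^1$, $\nabla_xZ^1$, $\delta^2\rho^1$, $\delta^2j^1$, and $M^1-M(E^1)$ are admissible. The function
\[
\mathcal N=\de_t\tr\big(M^1-M(E^1)\big)+2\sum_z\zeta_zE_z\cdot j_z-2E^1\cdot j^1
\]
is moderate.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Step 1: Proof of (i).}
Write $(t',x')=(t,x)-z$. On the support of $\zeta_z'$ we have $\tau/2\le|t'|\le\tau$, and
\[
\eta_\delta*g_z=\frac\mu{|t'|^d}\int\eta_\delta(v-v_*)\,G\Big(z;\frac{t'}r,y,v_*\Big)\Big|_{v_*=(x'-ry)/t'}\,dy .
\]
By Lemma~\ref{lem.cl}(i), each derivative in $(z,t,x,v)$ costs at most a factor $C/(\delta\tau)$. By Lemma~\ref{lem.quad}, we can replace $\sum_z$ by $h^{-d-1}\int dz$ with a negligible error. After a change of variables, this integral equals
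\[
\eps^{-1}\eta_\delta*_v\iint\tau^{-1}\zeta'(t'/\tau)\,G\Big((t-t',x-t'v-ry);\frac{t'}r,y,v\Big)\,dy\,dt' .
\]
Replacing the first argument of $G$ by $(t,x)$ costs $O(\tau/\eps)$ in every $C^k$. Next we integrate by parts in $t'$, using $\de_s\int G\,dy=-\eps\dv_v\int\hat E[G]G\,dy$. The result is
\[
\eta_\delta*\dv_v\iint\zeta(rs/\tau)\,\hat E[G]\,G\,dy\,ds,
\]
which differs from $-\dv_vR$ by a negligible function, by Lemma~\ref{lem.cl}(iv).

The function $\dv_vR$ is orthogonal to $1,v,|v|^2$. Mollification preserves $\rho$ and $j$, and it changes $\tr P$ by a multiple of $\delta^2\rho$. This proves the assertion for $\rho_z$, $j_z$, and $\tr P_z$. For the other three we apply $\Delta^{-1}$ and use $\de_tV_z=\sigma\dv Z_z$.

\smallskip\noindent{\bf Step 2: Proof of (ii).}
If $x\notin B'$ and $z\in\supp A$, then $|x-x_z|\gtrsim1$. We have $V_z=\eps\hat V(z;t'/r,x'/r)$. By Lemma~\ref{lem.cl}(i), derivatives in $t_z$ cost $1/r$ and derivatives in $x_z$ cost a constant. Thus the second case of Lemma~\ref{lem.quad} applies to $\zeta_zV_z$ and to all its derivatives in $(t,x)$. Up to a negligible error,
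\[
V^1(t,x)=h^{-d-1}\int\zeta(t'/\tau)\,\eps\hat V\big((t-t',x-x');t'/r,x'/r\big)\,dt'dx' .
\]
Here the derivatives in $(t,x)$ fall only on the parameter. Every $C^k$ norm is therefore $O(h^{-d-1}\mu\tau)=O(\tau/\eps)$. The same argument applies to $M^1$.

\smallskip\noindent{\bf Step 3: Proof of (iii).}
By (i), the terms in which a time derivative falls on $\zeta_z$ are negligible in $\de_tV^1$, $\de_t^2V^1$, $\de_tZ^1$, $\de_t\rho^1$, and $\de_tj^1$. On $D_z$ we have $\zeta_z=1$ and $\sd_z\lesssim h\le\delta^2$. The first five assertions now follow from Lemma~\ref{lem.cl}(ii) and \eqref{eq.far}--\eqref{eq.near}, since $\delta^2L/\eps\lesssim r^c$.

For the quadratic terms, put $\tilde E=\sum'\zeta_zE_z$ and $\tilde\jmath=\sum'\zeta_zj_z$, and write $\nabla=\nabla_{t,x}$. In each $D_z$, and outside their union,
\[
|\tilde E|+|\tilde\jmath|\lesssim\kappa,\qquad|\nabla\tilde E|\lesssim r^c,\qquad|\nabla\de_t\tilde E|+|\nabla\tilde\jmath|\lesssim L/\eps .
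\]
In $D_z$ we have $E^1=E_z+\tilde E$ and $j^1=j_z+\tilde\jmath$, so the self-interaction of the cluster $z$ cancels both in $M^1-M(E^1)$ and in $\mathcal N$. Three kinds of terms remain.

The first kind are $\sum'\zeta_zM(E_z)$ and $\sum'\zeta_zE_z\cdot j_z$. Outside $D_z$ we have $|E_z|\lesssim\mu h^{1-d}=h^2/\eps$, and each derivative costs at most $1/h$. We need at most two derivatives, so all these contributions are $O(\kappa/\eps)$.

The second kind are $M(\tilde E)$, $\de_tM(\tilde E)$, and $\tilde E\cdot\tilde\jmath$. Together with their gradients, they are $O(r^c+\kappa L/\eps)$.

The third kind occur only in $D_z$. They are $M(E_z,\tilde E)$, which is $O(h\sw)$, and $\de_tM(E_z,\tilde E)$, $E_z\cdot\tilde\jmath$, $\tilde E\cdot j_z$, which are $O(\sw)$. Their gradients are $O(\sw+\kappa\mu\,\sd_z^{-d-1})$. By \eqref{eq.near}, the total $L^1$ norm of these gradients is $O(r^c+\kappa L/\eps)$.

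Since $\kappa L/\eps\lesssim r^c$, the proof is complete.
\end{proof}

\section{Proof of Theorems~\ref{thm.h} and \ref{thm.flex}}\label{sec.proof}

\subsection{The iterative step}
The main part of the perturbation is $\eta_\delta*g^1$. We have to correct it so that its potential has compact support and the conservation laws \eqref{eq.mom} hold exactly. We first construct the corrected moments.

\begin{proof}[Proof of Proposition~\ref{prop.step}]
Let $\rho$ and $j$ be the density and the current of $f$. We look for $V',j',P',\sq'\in C_c^\infty(I\times B)$, with $P'$ symmetric, such that, for $\rho'=-\sigma\Delta V'$ and $E'=-\nabla V'$,
\begin{align}
\de_t\rho'+\dv j'&=0,\label{eq.m1}\\
\de_tj'+\dv\big(P'+M(E+E')-M(E)\big)&=0,\label{eq.m2}\\
\se':=\de_t\tr P'+\dv\sq'-2\big((E+E')\cdot(j+j')-E\cdot j\big)&=0.\label{eq.m3}
\end{align}
In this proof, the superscripts $0,1,2,3$ on potentials, fields, moments, and defects are labels. We divide the proof into six steps.

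\smallskip\noindent{\bf Step 1: Mass and momentum.}
Take $\chi\in C_c^\infty(B'')$ equal to $1$ near $\bar B'$, and set $V^2=\chi V^1$ and $\rho^2=-\sigma\Delta V^2$. By Lemma~\ref{lem.sum}(ii), $V^2-V^1$ and $\rho^2-\rho^1$ are negligible on $I\times B$. By \eqref{eq.mom} and Lemma~\ref{lem.sum}(i), so is $\de_t\rho^2+\dv j^1$, and this function has zero mean in $x$. Thus
\[
j^2=j^1-\cB(\de_t\rho^2+\dv j^1)
\]
satisfies \eqref{eq.m1}, and $j^2-j^1$ is negligible. For the same reasons,
\[
u=\de_tj^2+\dv(P^1+\chi M^1)
\]
is negligible. Since $\int j^2=\frac d{dt}\int x\rho^2=0$, we have $\int u\,dx=0$.

Since $\frac d{dt}\int x\wedge j^2=\int x\wedge u$, the angular momentum $\int x\wedge j^2$ is a negligible function of $t$. We remove it by subtracting from $j^2$ a combination, with negligible coefficients depending on $t$, of the divergence-free fields $e_i\de_k\chi-e_k\de_i\chi$. All the previous properties are preserved, and now $\int x\wedge u=0$.

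By Lemma~\ref{lem.bog}, $u=\dv S$ with $S$ symmetric and negligible. Then \eqref{eq.m2} holds for
\[
P^2=P^1+\chi M^1-M(E+E^2)+M(E)-S .
\]
All these functions are supported in $I\times B''$. Define $E^0$ and $j^0$ by $E+E^2=E^0+E^1$ and $j+j^2=j^0+j^1$. Then $E^0-E$ and $j^0-j$ are negligible, and
\begin{equation}\label{eq.P2}
P^2-P^1=M^1-M(E^1)-2M(E^0,E^1)+\text{negligible}.
\end{equation}
By Lemma~\ref{lem.sum}(iii), $P^2-P^1$ is admissible.

\smallskip\noindent{\bf Step 2: The energy defect.}
Let $\se^2$ be the left-hand side of \eqref{eq.m3} for $(V^2,j^2,P^2,\sq^1)$. From \eqref{eq.mom}, Lemma~\ref{lem.sum}(i), and \eqref{eq.P2},
\[
\se^2=\mathcal N-\sigma(d-2)\,\de_t(E^0\cdot E^1)-2E^0\cdot j^1-2E^1\cdot j^0+\text{negligible}.
\]
We write $\de_tE^1=-\nabla\de_tV^1$ and $j^1=\dv\nabla Z^1$, and move one derivative onto $E^0$. By Lemma~\ref{lem.sum}(iii), we obtain
\begin{equation}\label{eq.e2}
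\se^2=\dv\tilde\sq+\tilde\se,\qquad\tilde\sq\text{ admissible},\quad\tilde\se\text{ moderate}.
\end{equation}
After multiplying by a cut-off equal to $1$ on $B''$, we can assume that $\tilde\sq$ and $\tilde\se$ have compact support in $I\times B$.

\smallskip\noindent{\bf Step 3: The virial obstruction.}
A heat flux can remove $\tilde\se$ only if its mean in $x$ vanishes. Let us compute the mean of the energy defect for any compactly supported solution of \eqref{eq.m1}--\eqref{eq.m2}. Put
\[
\mathcal U[V']=\int\big(|E+E'|^2-|E|^2\big)\,dx=\int\big(2\sigma\rho V'+|\nabla V'|^2\big)\,dx .
\]
The continuity equations for $\rho$ and $\rho'$ give
\begin{equation}\label{eq.W1}
\int\se'\,dx=\frac{dW}{dt},\qquad\text{where }\ W=\int\tr P'\,dx+\sigma\,\mathcal U[V'].
\end{equation}
They also give, with \eqref{eq.m2}, $\frac{d^2}{dt^2}\int|x|^2\rho'=2\int\tr P'+\sigma(d-2)\,\mathcal U[V']$. Since $\int|x|^2\rho'=-2d\sigma\int V'$, the function $W$ depends only on $V'$:
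\begin{equation}\label{eq.W2}
W[V']=\sigma\Big(\frac{4-d}2\,\mathcal U[V']-d\int\de_t^2V'\,dx\Big).
\end{equation}
Let $W_*=W[V^2]$, which has compact support in $I$. By \eqref{eq.e2}, $\frac d{dt}W_*=\int\tilde\se\,dx$. Hence
\[
\|W_*\|_{C^1}+\|\de_t^2W_*\|_{L^1}\lesssim r^c .
\]

We cancel $W_*$ by a perturbation supported away from the clusters. By Definition~\ref{defi.sub}(iii), there is a ball $B^*\Subset B\setminus\bar B''$ such that $\de_\nu\rho\ne0$ on $\bar I\times B^*$. Fix a probability density $\psi^*\in C_c^\infty(B^*)$. We look for
\[
V^3=m(t)\psi^*+n(t)\,\de_\nu\psi^*\qquad\text{with}\qquad W[V^3]=-W_* .
\]
If $d=4$, we take $m=-\int V^2dx$ and $n=0$, so that $\ddot m=\sigma W_*/d$. If $d\ne4$, we take
\[
m(t)=\frac\sigma d\,\vartheta(t)\int_{-\infty}^t(t-t')\,W_*(t')\,dt' .
\]
Here $\vartheta$ is a fixed cut-off that equals $1$ up to a time beyond the support of $W_*$ and vanishes near the right endpoint of $I$. The integral is affine in $t$ wherever $\vartheta'\neq0$. Thus $e:=d\,\ddot m-\sigma W_*$ is negligible and compactly supported. By \eqref{eq.W2}, it remains to solve
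\[
\tfrac{4-d}2\,\mathcal U[m\psi^*+n\,\de_\nu\psi^*]=e .
\]
At $m=n=0$, the derivative in $n$ of the left-hand side is $(d-4)\sigma\int\psi^*\de_\nu\rho\ne0$. The implicit function theorem gives $n=\Xi(t,m,e)$, for a fixed smooth function $\Xi$ with $\Xi(t,0,0)=0$.

In both cases $m$ and $n$ have compact support in $I$, and
\begin{equation}\label{eq.mn}
\|(m,n)\|_{C^3}+\|\de_t^4(m,n)\|_{L^1}\lesssim r^c .
\end{equation}
Define
\[
\rho^3=-\sigma\Delta V^3,\qquad j^3=\sigma\nabla\de_tV^3,\qquad P^3=-\sigma\de_t^2V^3\,{\rm Id}-M(E+E^3)+M(E).
\]
These solve \eqref{eq.m1}--\eqref{eq.m2}. Let $\se^3$ be their energy defect with zero heat flux. By \eqref{eq.mn}, the functions $\rho^3,j^3,P^3,\se^3$ are admissible. By \eqref{eq.W1}, $\int(\tilde\se+\se^3)\,dx=0$ for every $t$. The two perturbations have disjoint supports, so their defects add. Therefore
\[
V'=V^2+V^3,\qquad j'=j^2+j^3,\qquad P'=P^2+P^3,\qquad\sq'=\sq^1-\tilde\sq-\cB(\tilde\se+\se^3)
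\]
solve \eqref{eq.m1}--\eqref{eq.m3} exactly. Using also \eqref{eq.Badm}, we see that $(\rho',j',P',\sq')-(\rho^1,j^1,P^1,\sq^1)$ is admissible.

\smallskip\noindent{\bf Step 4: The perturbation.}
Let $H_k\in C_c^\infty(\cV)$ be a family dual to the linearly independent polynomials $1$, $v_i$, $v_iv_l$ ($i\le l$), and $|v|^2v_i$. We set $V_g=V'$ and
\[
g=\eta_\delta*g^1+g^{\rm cor},\qquad g^{\rm cor}=\sum_k\alpha_k(t,x)H_k(v),
\]
where the $\alpha_k$ are chosen so that $g$ has moments $(\rho',j',P',\sq')$. Mollification changes $P^1$ and $\sq^1$ only by multiples of $\delta^2\rho^1\,{\rm Id}$ and $\delta^2j^1$. Hence the $\alpha_k$ are admissible.

For $v\notin\cV$ we have $g\ge0$. For $v\in\bar\cV$, Lemma~\ref{lem.cl}(iii) gives
\[
f+g\ge\min_{\bar I\times\bar B\times\bar\cV}f-Cr^c+(c\,\eps^2-C\delta^2)\,\sw>0
\]
for small $r$, because $\delta^2=\eps^4$. Condition (iii) of Definition~\ref{defi.sub} is not affected by $g$. Together with \eqref{eq.m1}--\eqref{eq.m3}, this shows that $(f+g,V+V_g)$ is a subsolution.

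Next, $\eta_\delta*g^1\lesssim\delta^{-d}\rho^1\lesssim\delta^{-d}(\kappa+\sw)$. By \eqref{eq.wp} and the choice of $a$,
\[
\sup_t\|g_t\|_{L^p}^p\lesssim r^c+(\delta^{-d}\kappa)^p+\eps^{p-2-2dp}r^{3-2p}\lesssim r^c .
\]
For the field we have
\begin{equation}\label{eq.Eg}
E_g=\sum_zE_z1_{D_z}+O(r^c),\qquad|E_z|+|E_z|^2\lesssim\sw\ \text{ in }D_z,\qquad|E_z|\lesssim1\ \text{ outside }D_z .
\end{equation}
In particular, $\sup_t\|E_g\|_{L^2}\lesssim r^c$.

\smallskip\noindent{\bf Step 5: The nonlinear term.}
Write
\[
(E+E_g)(f+g)-Ef=\sum_z\zeta_zE_z\,\eta_\delta*g_z+Y_1,
\]
where
\[
Y_1=E_gf+Eg+E_g\,g^{\rm cor}+\sum_z\zeta_z(E_g-E_z)\,\eta_\delta*g_z .
\]
The first two terms of $Y_1$ are $O(r^c)$ in $L^1$, by Step 4. The third is $O(r^c+\delta^2)$ in $L^1$, by \eqref{eq.near} and \eqref{eq.Eg}. For the last one, \eqref{eq.far} and \eqref{eq.Eg} give $\sum_z\zeta_z|E_g-E_z|\rho_z\lesssim\sw+\kappa$. Thus $\|Y_1\|_{L^1}\lesssim r^c$.

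By Lemma~\ref{lem.cl}(iv) and \eqref{eq.borncost},
\[
\limsup_{r\downarrow0}\sum_z\iint\zeta_z|E_z|\rho_z\le\frac{C(d,p)}\ell\int A^2\,dz\le C(d,p)\cost(R).
\]
This proves \eqref{eq.step3} for small $r$.

\smallskip\noindent{\bf Step 6: The new flux.}
Since $\eta$ is radial, $v\eta(v)=-\nabla\tilde\eta(v)$ for some $\tilde\eta\in C_c^\infty$. With $\tilde\eta_\delta=\delta^{-d}\tilde\eta(\cdot/\delta)$, we have
\[
\cT(\eta_\delta*g^1)=\eta_\delta*\cT g^1+\dv_vY_2,\qquad Y_2=-\delta^2\,\tilde\eta_\delta*\nabla_xg^1 .
\]
On the one hand, $\|\nabla_xg_z(t)\|_{L^1}\lesssim\mu/r$. On the other hand, $(t-t_z)\nabla_xg_z=\mu r^{-d}\nabla_vG-\nabla_vg_z$, so that $|t-t_z|\,\|\tilde\eta_\delta*\nabla_xg_z(t)\|_{L^1}\lesssim\mu/\delta$. Consequently,
\[
\|Y_2\|_{L^1}\lesssim\delta^2h^{-d-1}\frac\mu\delta L=\eps L .
\]

Each $g_z$ is an exact solution, so $\cT g^1=\sum_z\zeta_z'g_z-\dv_v\sum_z\zeta_zE_zg_z$. Collecting all terms,
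\[
\cT g+\dv_v\big((E+E_g)(f+g)-Ef\big)+\dv_vR=\dv_v(Y_1+Y_2)+Y_3,
\]
where
\[
Y_3=\Big(\sum_z\zeta_z'\,\eta_\delta*g_z+\dv_vR\Big)+\cT g^{\rm cor}.
\]
By Lemma~\ref{lem.sum}(i) and the admissibility of the $\alpha_k$, we have $\|Y_3\|_{L^1}\lesssim r^c$.

By \eqref{eq.m1}--\eqref{eq.m3}, the left-hand side above is orthogonal to $1,v,|v|^2$. Hence $\int Y_3\,dv=0$, and $R'=Y_1+Y_2+\cB_vY_3$ is a flux satisfying \eqref{eq.step1}. Its velocity support lies in a fixed compact subset of $\cW$, and $\|R'\|_{L^1}\lesssim r^c$. By Lemma~\ref{lem.cl}(i), every derivative of every function in the construction is bounded by some power of $1/r$. In particular, $\|\nabla_vR'\|_{L^\infty}\lesssim r^{-C}$. Lemma~\ref{lem.atoms}, used at the scale $r^{C+1}$, gives $[R']\lesssim Lr^c+r$. Thus \eqref{eq.step2} holds for small $r$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm.h}]
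We can assume that $p_0>4/3$. Let $p_n\uparrow3/2$. We construct subsolutions $(f_n,V_n)$ with collision terms $\dv_vR_n$, starting from $(f,V)$ and $R_0=\cB_vQ$.

At stage $n$, we decompose $R_n$ into finitely many atoms of total cost at most $2[R_n]$. We apply Proposition~\ref{prop.step}, with exponent $p_n$, to each of them in turn, and we let $R_{n+1}$ be the sum of the new fluxes. If the tolerances are small enough, then
\begin{gather*}
\sup_t\big(\|f_{n+1}-f_n\|_{L^{p_0}\cap L^{p_n}}+\|E_{n+1}-E_n\|_{L^2}\big)\le2^{-n-1}\lambda,\qquad[R_{n+1}]\le\frac{2^{-n}}{1+C(d,p_{n+1})},\\
\|E_{n+1}f_{n+1}-E_nf_n\|_{L^1}\le2C(d,p_n)[R_n]+2^{-n}.
\end{gather*}
Hence $f_n-f\to g$ in $C_tL^p$ for all $p<3/2$, and $V_n-V\to V_g$ in $C_tH^1$. Moreover, $E_nf_n$ converges in $L^1$. Passing to an a.e.\ convergent subsequence, we see that its limit is $(E+E_g)(f+g)$. Since $R_n\to0$ in $L^1$, this proves (i) and (ii).

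The moments of $f_n-f$ satisfy \eqref{eq.m1}--\eqref{eq.m3} and have compact support. Therefore (iii) holds for each $n$ by \eqref{eq.W1}, and it passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.flex}]
Let $(t_0,x_0)$ be the given point. Since $\bar\rho\ge0$ and $\nabla\bar\rho(t_0,x_0)\ne0$, we have $\bar f(t_0,x_0,v)>0$ for some $v$. Thus $(\bar f,\bar V)$ is a subsolution with $Q=0$, for a small neighborhood $I\times B$ of $(t_0,x_0)$ and suitable balls $\cV\Subset\cW$.

Take $0\ne H\in C_c^\infty(\cV)$ orthogonal to all polynomials of degree at most $3$, and $\vartheta\in C_c^\infty(I\times B)$ with $\vartheta(t_0,\cdot)\not\equiv0$. The function $\bar f+s\vartheta H$ has the same moments as $\bar f$ up to order three. Hence $(\bar f+s\vartheta H,\bar V)$ is a subsolution for small $|s|$. We apply Theorem~\ref{thm.h} to it, and set $f=\bar f+s\vartheta H+g$. Since $V_g$ has compact support in $\Omega$, the potential of $f$ is $\bar V+V_g$. So $f$ is a weak solution satisfying (i)--(iii).

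Let $\beta\in C^1_c(\R)$ satisfy $\beta(u)=u^2$ on an interval containing $0$ and all the values of these subsolutions, and put
\[
\mathcal C_t(f)=\iint\big(\beta(f_t)-\beta(\bar f_t)\big)\,dx\,dv .
\]
The map $s\mapsto\mathcal C_{t_0}(\bar f+s\vartheta H)$ is a polynomial of degree exactly two. By Theorem~\ref{thm.h}(i), $\mathcal C_{t_0}(f)$ can be made arbitrarily close to $\mathcal C_{t_0}(\bar f+s\vartheta H)$. In this way we obtain infinitely many solutions with distinct nonzero values of $\mathcal C_{t_0}(f)$.

Suppose that one of them were renormalized. The functions $\beta(f)-\beta(\bar f)$ and $E\beta(f)-\bar E\beta(\bar f)$ are supported in $\bar I\times\bar B\times\bar\cW$, and $\bar f$ is smooth near this set. Subtracting the equations for $\beta(f)$ and $\beta(\bar f)$, we find that the continuous function $t\mapsto\mathcal C_t(f)$ is constant. It vanishes outside $I$, which is a contradiction.
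\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.uniq}]
By \cite{Pfa92,LP91} there is a smooth, compactly supported, energy conserving solution $\bar f$ on $[0,T]$. Its density is not constant in $x$, so Theorem~\ref{thm.flex} gives the second assertion.

Now let $f\in L^{3/2}$ be a weak solution with bounded velocities. By Theorem~\ref{thm.rig}, it is renormalized. Choose a bounded $\beta\in C^1$ with $0\le\beta(u)\le u$ for $u\ge0$, whose zero set in $[0,\infty)$ is $[0,\|f_0\|_{L^\infty}]$. Integrating the equation for $\beta(f)$ gives $\int\beta(f_t)=0$. Hence $f$ is bounded, and so is $\rho$. By Loeper's theorem \cite{Loe06}, there is at most one weak solution with bounded density and given initial datum. Thus $f=\bar f$.
\end{proof}

\section*{Appendix}

Here we prove the three auxiliary lemmas used above.

\subsection*{Proof of Lemma~\ref{lem.bog}}
Let $\omega\in C_c^\infty(\frac12B)$ have integral one. Bogovski\u\i's operator is
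\[
\cB u(x)=\int u(x-y)\,y\int_1^\infty\omega\big(x+(s-1)y\big)s^{d-1}\,ds\,dy .
\]
It satisfies $\dv\cB u=u-\omega\int u$ and has the stated support property \cite{Bog79}. Its kernel, and all the $x$-derivatives of its kernel, are $O(|y|^{1-d})$. This gives all the bounds.

For the second part, let $Y_{ik}=(\cB u_i)_k$, and split $Y=Y^s+Y^a$ into its symmetric and antisymmetric parts. Since $\int Y_{ik}=-\int x_ku_i$, we have $\int Y^a=0$. Put $X_{ikl}=(\cB Y^a_{ik})_l$, which is antisymmetric in $(i,k)$. Then
\[
S_{ik}=Y^s_{ik}+\sum_l\de_l(X_{ilk}+X_{kli})
\]
is symmetric, and $\sum_k\de_kS_{ik}=\sum_k\de_k(Y^s_{ik}+Y^a_{ik})=u_i$. \qed

\subsection*{Proof of Lemma~\ref{lem.atoms}}
We can assume that $\cW=B_1$. For a ball $J$ with center $v_J$, let $\omega_J\in C_c^\infty(J)$ be the rescaling to $J$ of a fixed radial probability density. Given a field $X(v)$, let $\mathcal P_JX$ be the unique field of the form $\omega_J(v)\,(b_0+b_1(v-v_J))$ that has the same values of $\int X$ and $\int v\cdot X$ as $X$. If $X$ is supported in a fixed dilate of $J$, then $|J|\sup|\mathcal P_JX|\lesssim\|X\|_{L^1_v}$.

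Using a partition of unity with bounded overlap, write $R=\sum_iX_i$, where $X_i$ is supported in $B_\ell(v_i)$ and $v_i\in K$. Put $t_k=(8/9)^k$, and let $N$ be the last index with $t_N\ge\ell$. Consider the balls
\[
J_{i,k}=B_{t_k/8}\big((1-t_k)v_i\big),\qquad0\le k\le N .
\]
They satisfy $J_{i,k+1}\Subset2J_{i,k}$ and $4J_{i,k}\Subset\cW$. The ball $J_{i,0}=B_{1/8}$ does not depend on $i$, and $\mathcal P_{B_{1/8}}R=0$ because $R$ is a flux. Therefore
\[
R=\sum_i\big(X_i-\mathcal P_{J_{i,N}}X_i\big)+\sum_i\sum_{k<N}\big(\mathcal P_{J_{i,k+1}}X_i-\mathcal P_{J_{i,k}}X_i\big).
\]
Each term of the second sum is an atom for the ball $2J_{i,k}$, of cost $O(\|X_i\|_{L^1})$. For small $\ell$, each term of the first sum is an atom for $B_{2\ell}(v_i)$. Its cost is estimated by means of
\[
\ell^d\sup_{B_\ell(v_i)}|R|\lesssim\int_{B_\ell(v_i)}|R|\,dv+\ell^{d+1}\|\nabla_vR\|_{L^\infty}.
\]
We conclude by summing, since $N\lesssim|\log\ell|$ and there are $O(\ell^{-d})$ indices $i$. \qed

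\subsection*{Proof of Lemma~\ref{lem.cl}}
We divide the proof into three steps.

\smallskip\noindent{\it Step 1: Moments and potentials.}
Let $G$ be any profile with bounded velocity support. Let $\varpi$ be a polynomial, and put $\hat m(s,x)=\int\varpi(v)G(s,x-sv,v)\,dv$. For $|\alpha|+|\gamma|\le n$, we claim that
\begin{equation}\tag{A.1}\label{eq.A1}
|\de_x^\alpha\de_z^\gamma\hat m|\lesssim\|G(s)\|_{n,a}\,\jb s^a\jb{s,x}^{-d-a-|\alpha|}.
\end{equation}
If $|s|\le1$ or $|x|\ge C\jb s$, then $\jb{x-sv}\approx\jb{s,x}$, and we differentiate $G$ in $y$. Otherwise we write $\hat m=|s|^{-d}\int(\varpi G)(s,y,\frac{x-y}s)\,dy$ and differentiate in $v$.

Next, suppose that $|\de^\beta u|\le\jb s^a\jb{s,x}^{-d-a-|\beta|}$ for all $|\beta|\le|\alpha|$. Then
\begin{equation}\tag{A.2}\label{eq.A2}
|\de^\alpha\Delta^{-1}u|+\jb{s,x}\,|\de^\alpha\nabla\Delta^{-1}u|\lesssim\jb{s,x}^{2-d-|\alpha|}.
\end{equation}
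To see this, split $u$ by a cut-off on the ball of center $x$ and radius $\jb{s,x}/2$. Inside the ball, put $\de^\alpha$ on $u$ and use the local integrability of the kernel and of its gradient. Outside, put $\de^\alpha$ on the kernel and use $\|u\|_{L^1}\lesssim1$.

For bounded $v$ we have $\jb{s,y+sv}\approx\jb{s,y}$. Hence, for $|\alpha|+|\beta|+|\gamma|\le n$,
\begin{equation}\tag{A.3}\label{eq.A3}
\big|\de_y^\alpha\de_v^\beta\de_z^\gamma\big(\hat E[G](s,y+sv)\big)\big|\lesssim\|G(s)\|_{n,a}\,\jb{s,y}^{1-d-|\alpha|}.
\end{equation}
No derivative is lost in this estimate. All these bounds hold also with $a/2$ in place of $a$.

\smallskip\noindent{\it Step 2: Existence and (i).}
The datum in \eqref{eq.G} is smooth and compactly supported. By the classical local theory \cite{Hor81}, there is a smooth solution, depending smoothly on $z$, that can be continued as long as its velocities remain bounded.

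By \eqref{eq.A3}, the transporting field $\eps(-s\hat E,\hat E)$ and its derivatives up to order $n$ are bounded by $C\eps\|G\|_{n,a}\jb s^{2-d}\jb y^{-|\alpha|}$. We differentiate \eqref{eq.G}, multiply by the weights, and integrate along characteristics. This gives
\[
\|G(s)\|_{n,a}\le\|G(0)\|_{n,a}+C_n\eps\,\Big|\int_0^s\jb{s'}^{2-d}\|G(s')\|_{n,a}^2\,ds'\Big| .
\]
We have $\|G(0)\|_{n,a}\lesssim1$ and $\eps\int_0^{\tau/r}\jb s^{2-d}ds\lesssim\eps L\to0$. A continuity argument shows that, for each $n$ and small $r$, $\|G(s)\|_{n,a}\le2\|G(0)\|_{n,a}$ on $|s|\le\tau/r$. It shows at the same time that $v$ changes by $O(\eps)$ and $y$ by $O(\eps L)$ along characteristics. For fixed $z$, the same argument without $z$-derivatives gives these bounds on $G$ with an additional factor $A(z)$.

The equation now yields $\|\de_sG\|_{n,a}\lesssim\eps\jb s^{2-d}\le\jb s^{-1}$. Higher derivatives in $s$ are bounded by induction. Indeed, $\de_s\hat m$ is a moment of $\de_sG$ minus the divergence of a moment of $G$. So, once $\de_s^iG$ is controlled for $i\le k$, applying $\de_s^k$ in \eqref{eq.A1}--\eqref{eq.A3} gains a factor $\jb s^{-k}$. Differentiating \eqref{eq.G} $k$ times then controls $\de_s^{k+1}G$. This proves (i).

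\smallskip\noindent{\it Step 3: Proof of (ii)--(iv).}
The bounds in (ii) without time derivatives are rescalings of \eqref{eq.A1} and \eqref{eq.A2}. By the Vlasov equation, $\de_tm_z$ is the divergence of a moment plus $E_z$ times a moment. Since $|E_z|\lesssim\sd_z^{-1}$, this gives the bound for $\de_tm_z$. By \eqref{eq.mom},
\[
\de_tV_z=\sigma\dv\Delta^{-1}j_z,\qquad\de_tZ_z=-\dv\Delta^{-1}\big(P_z+M(E_z)\big),\qquad\de_t^2V_z=\sigma\dv\de_tZ_z .
\]
As $2d-2\ge d+a$, the stress $M(\hat E[G])$ also satisfies the hypothesis of \eqref{eq.A2}. This proves (ii).

In the situation of (iii), we have $\jb y\lesssim\sd_z/r\ll\tau/r$. The corresponding characteristic starts at a point where $\chi_0=\Lambda=1$, and at a distance $O(\eps L)$ from $y$. Hence $G\gtrsim\eps A\jb y^{-d-a}$, and
\[
g_z\gtrsim\eps A\mu\,r^a\sd_z^{-d-a}\gtrsim\eps^2A\mu\,\sd_z^{-d}.
\]

Finally, integrating the bound on $\de_sG$ gives
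\[
\|G(s)-F_0\|_{n,a/2}\lesssim\eps L+(r/\tau)^{a/2}\lesssim r^c .
\]
We use \eqref{eq.A3} with $a/2$, and the fact that $\int_{|s|\ge\tau/2r}\jb s^{1-d}ds\lesssim r/\tau$. It follows that replacing $G$ by $F_0$, and removing the time cut-off, changes $\iint\zeta\hat E[G]G\,dy\,ds$ by a negligible function. In the same way, it changes $\iiint|\hat E[G]|G$ by $O(r^c)$. The scaling factor for $\iint|E_z|\rho_z$ is $\eps\mu=h^{d+1}$. Thus (iv) follows from Lemma~\ref{lem.prof}. \qed

\begin{thebibliography}{MMZ94}

\bibitem[Amb04]{Amb04} L. Ambrosio, \emph{Transport equation and Cauchy problem for BV vector fields}, Invent. Math. 158 (2004).

\bibitem[ACF15]{ACF15} L. Ambrosio, M. Colombo, A. Figalli, \emph{Existence and uniqueness of maximal regular flows for non-smooth vector fields}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem[ACF17]{ACF17} L. Ambrosio, M. Colombo, A. Figalli, \emph{On the Lagrangian structure of transport equations: the Vlasov--Poisson system}, Duke Math. J. 166 (2017).

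\bibitem[AC14]{AC14} L. Ambrosio, G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).

\bibitem[BBN20]{BBN20} C. Bardos, N. Besse, T. T. Nguyen, \emph{Onsager-type conjecture and renormalized solutions for the relativistic Vlasov--Maxwell system}, Quart. Appl. Math. 78 (2020).

\bibitem[BD85]{BD85} C. Bardos, P. Degond, \emph{Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).

\bibitem[Bog79]{Bog79} M. E. Bogovski\u\i, \emph{Solution of the first boundary value problem for the equation of continuity of an incompressible medium}, Soviet Math. Dokl. 20 (1979).

\bibitem[BBC16]{BBC16} A. Bohun, F. Bouchut, G. Crippa, \emph{Lagrangian solutions to the Vlasov--Poisson system with $L^1$ density}, J. Differential Equations 260 (2016).

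\bibitem[BC13]{BC13} F. Bouchut, G. Crippa, \emph{Lagrangian flows for vector fields with gradient given by a singular integral}, J. Hyperbolic Differ. Equ. 10 (2013).

\bibitem[BCD21]{BCD21} E. Bru\`e, M. Colombo, C. De Lellis, \emph{Positive solutions of transport equations and classical nonuniqueness of characteristic curves}, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem[BCK24]{BCK24} E. Bru\`e, M. Colombo, A. Kumar, \emph{Sharp nonuniqueness in the transport equation with Sobolev velocity field}, arXiv:2405.01670.

\bibitem[CC21]{CC21} L. Caravenna, G. Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, Comm. Partial Differential Equations 46 (2021).

\bibitem[CDL08]{CDL08} G. Crippa, C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).

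\bibitem[DS09]{DS09} C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).

\bibitem[DL88]{DL88} R. J. DiPerna, P.-L. Lions, \emph{Solutions globales d'\'equations du type Vlasov--Poisson}, C. R. Acad. Sci. Paris S\'er. I Math. 307 (1988).

\bibitem[DL89]{DL89} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem[FR18]{FR18} X. Fern\'andez-Real, \emph{The Lagrangian structure of the Vlasov--Poisson system in domains with specular reflection}, Comm. Math. Phys. 364 (2018); arXiv:1712.01138.

\bibitem[Hor81]{Hor81} E. Horst, \emph{On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation I}, Math. Methods Appl. Sci. 3 (1981).

\bibitem[HH84]{HH84} E. Horst, R. Hunze, \emph{Weak solutions of the initial value problem for the unmodified non-linear Vlasov equation}, Math. Methods Appl. Sci. 6 (1984).

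\bibitem[HWX26]{HWX26} F. Huang, J. Wu, H. Xiong, \emph{Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system}, arXiv:2612.09784.

\bibitem[Huy26]{Huy26} L. Huysmans, \emph{The sharp well-posedness threshold for transport and applications to fluid equations}, arXiv:2612.05928.

\bibitem[Iac26]{Iac26} M. Iacobelli, \emph{Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation}, arXiv:2610.31629.

\bibitem[IO16]{IO16} P. Isett, S.-J. Oh, \emph{On nonperiodic Euler flows with H\"older regularity}, Arch. Ration. Mech. Anal. 221 (2016).

\bibitem[Li26]{Li26} X. Li, \emph{Sharp nonuniqueness for the Vlasov--Navier--Stokes system}, arXiv:2611.18554.

\bibitem[LP91]{LP91} P.-L. Lions, B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991).

\bibitem[Loe06]{Loe06} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density}, J. Math. Pures Appl. 86 (2006).

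\bibitem[MMZ94]{MMZ94} A. J. Majda, G. Majda, Y. Zheng, \emph{Concentrations in the one-dimensional Vlasov--Poisson equations I}, Phys. D 74 (1994).

\bibitem[Mis00]{Mis00} S. Mischler, \emph{On the trace problem for solutions of the Vlasov equation}, Comm. Partial Differential Equations 25 (2000).

\bibitem[MS18]{MS18} S. Modena, L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE 4 (2018).

\bibitem[Pfa92]{Pfa92} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992).

\bibitem[Sch80]{Sch80} W. M. Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. 785, Springer, 1980.

\end{thebibliography}

\end{document}
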